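\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\ex}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\llcorner}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\wto}{\rightharpoonup}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}

\title{Regularity of the singular set for Mumford-Shah minimizers in $\R^N$ near a minimal cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} Let $(u,K)$ be a Mumford-Shah minimizer in an open subset of $\R^N$, $N\geq3$. We prove that if $K$ is close in Hausdorff distance to a simplex cone (a hyperplane, a cone of type $\mathbb Y$ or $\mathbb T$, or one of their higher analogues), then in a smaller ball $K$ is a $C^{1,\alpha}$ perturbation of this cone. We also prove that no other minimal cone has this property. For cones of type $\mathbb T$ we obtain the exponent $\alpha=\pi/\arccos(-1/3)-1\approx0.644$, and we show that it is optimal.

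\section*{Introduction}

To find the contours of an image $g\in L^\infty(\Omega)$, $\Omega\subset\R^N$, Mumford and Shah \cite{ms} minimize
$$J(u,K)=\int_{\Omega\setminus K}|\nabla u|^2+\int_{\Omega\setminus K}(u-g)^2+H^{N-1}(K)$$
over closed sets $K$ and functions $u\in W^{1,2}_{loc}(\Omega\setminus K)$. Minimizers exist by \cite{dcl}. In the plane, their conjecture on the structure of $K$ has recently been proved \cite{dea,oa}.

Much less is known for $N\geq3$. Ambrosio, Fusco and Pallara \cite{afp1} showed that $K$ is a $C^{1,\alpha}$ hypersurface wherever it is flat and the energy of $u$ is small. In $\R^3$, Lemenant \cite{le} proved regularity near the two other minimal cones, $\mathbb Y$ and $\mathbb T$, with an unspecified exponent. His proof rests on Taylor's theorem \cite{ta} for almost minimal sets, in the form given by David \cite{d3}, and he observed that a version of that theorem in higher dimension was lacking. Such a version was announced by White \cite{wh}. For varifolds with controlled mean curvature, the cones $\mathbb Y$ and $\mathbb T$ are treated in every dimension by Simon \cite{si} and by Colombo, Edelen and Spolaor \cite{ces}, but these results do not cover almost minimal sets. For Almgren minimizers in $\R^3$, see also the recent paper \cite{cl}.

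Here we remove the restriction on the dimension, we find all the cones for which the theorem holds, and we compute the best exponent for $\mathbb T$. Throughout, $N\geq3$, $d=N-1$, $\Ha=H^{N-1}$ and $B_r=B(0,r)$. We use the same minimizers as \cite{d,le}.

\begin{defin}
A pair $(u,K)$ is admissible if $K$ is closed in $\Omega$, $u\in W^{1,2}_{loc}(\Omega\setminus K)$, and $\int_{B\setminus K}|\nabla u|^2+\Ha(K\cap B)$ is finite for all balls $B\Subset\Omega$. An admissible pair $(v,L)$ is a competitor in $B$ if it agrees with $(u,K)$ outside $B$, and if any two points of $\Omega\setminus(B\cup K)$ in different components of $\Omega\setminus K$ are in different components of $\Omega\setminus L$. Let $h\geq0$ be nondecreasing, with $h(0+)=0$. We call $(u,K)$ a minimizer with gauge $h$ if
$$\int_{B\setminus K}|\nabla u|^2+\Ha(K\cap B)\leq\int_{B\setminus L}|\nabla v|^2+\Ha(L\cap B)+r^dh(r)$$
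for every ball $B\Subset\Omega$ of radius $r$ and every competitor in $B$. It is reduced if $K$ is the support of $\Ha\res K$.
\end{defin}

Minimizers of $J$ have gauge $C\|g\|_\infty^2r$. We put $\omega_2(x,r)=r^{-d}\int_{B(x,r)\setminus K}|\nabla u|^2$, and
$$D_{x,r}(K,Z)=\frac1r\max\Big\{\sup_{K\cap B(x,r)}\dist(\cdot,Z),\ \sup_{Z\cap B(x,r)}\dist(\cdot,K)\Big\}.$$

\begin{defin}
For $1\leq k\leq N$, let $p_0,\dots,p_k\in\R^k\subset\R^N$ be the vertices of a regular simplex with unit edges, centered at $0$. Put
$$n_{ij}=p_i-p_j,\qquad V_i=\{x:n_{ij}\cdot x>0\text{ for all }j\neq i\},\qquad F_{ij}=\overline V_i\cap\overline V_j,$$
and $Z_k=\bigcup_{i<j}F_{ij}$. A simplex cone of type $k$ centered at $x$ is a set $x+R(Z_k)$, $R\in O(N)$.
\end{defin}

Types $1,2,3$ are the hyperplanes and the cones $\mathbb Y$ and $\mathbb T$. All simplex cones are minimal, by Lawlor and Morgan \cite{lm}. For $k\geq3$, let $\mu_k$ be the least positive degree of a homogeneous harmonic function with Neumann condition on the $(k-1)$-dimensional convex cone $F_{01}\cap\R^k$. We shall see that $\mu_k>1$. Set
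$$\alpha_1=\alpha_2=1,\qquad\alpha_k=\min\{1,\mu_3-1,\dots,\mu_k-1\};\qquad\text{thus }\ \alpha_3=\frac{\pi}{\arccos(-1/3)}-1 .$$

Our main result is the following.

\begin{theo}\label{main}
Let $1\leq k\leq N$ and $b,\eta,\alpha>0$. Assume either that $\alpha<\alpha_k$ and $\alpha\leq b/2$, or that $k=3$ and $\alpha=\alpha_3<b/2$. There are $\varepsilon,c\in(0,1)$ with the following property. Let $(u,K)$ be a reduced minimizer with gauge $h$ in $\Omega\supset B(x,r)$, and let $Z$ be a simplex cone of type $k$ centered at $x$, such that
$$D_{x,r}(K,Z)\leq\varepsilon\qquad\text{and}\qquad h(t)\leq\varepsilon(t/r)^b\quad\text{for }t\leq r.$$
Then there is a diffeomorphism $\phi$ of $\R^N$ such that $\|\phi-\id\|_{C^{1,\alpha}}\leq\eta$ and
$$\frac{K-x}{cr}\cap B_1=\phi(Z-x)\cap B_1 .$$
All tangent cones of $K$ in $B(x,cr)$ are simplex cones.

For reduced minimizers of $J$, the hypothesis on $h$ can be replaced by $r\leq1$ and $r\|g\|_\infty^2\leq\varepsilon$. Then every $\alpha<\alpha_k$ is allowed, and so is $\alpha=\alpha_3$ when $k=3$.
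\end{theo}

To our knowledge, the cones of type $k\geq4$ had not been treated before, even for minimal partitions. The next two theorems show what cannot be improved. In particular some power decay of $h$ is necessary.

\begin{theo}\label{sharp}
In each of the following cases, the conclusion of Theorem \ref{main} is false for every choice of $\varepsilon$, $c$ and $\eta$:
{\rm(a)} $b/2<\alpha<1$, for any $k$;
{\rm(b)} $k=3$ and $\alpha>\alpha_3$, even if $h=0$.
\end{theo}

It was noticed in \cite{ces} that $\mathbb T$ carries Jacobi fields which are not $C^{2,\alpha}$, and the authors suspected that $C^{1,\alpha}$ regularity is the best possible there. Part (b) gives the exact threshold.

By a \emph{minimal cone} we mean the closed, nonempty boundary of a partition of $\R^N$ into finitely many cones which minimizes perimeter under compactly supported changes.

\begin{theo}\label{converse}
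Let $Z\subset\R^N$ be a minimal cone which is not a simplex cone. There is $\eta>0$ such that, for every $\varepsilon>0$, one can find a reduced minimizer $(0,K)$ in $B_1$, with gauge $h(t)=\varepsilon t$ and $D_{0,1}(K,Z)\leq\varepsilon$, with the following property. There is no $C^1$ diffeomorphism $\phi$ such that $|\phi(0)|+|D\phi(0)-\id|\leq\eta$ and $K=\phi(Z)$ near $\phi(0)$.
\end{theo}

So Theorem \ref{main} holds exactly for simplex cones. No classification of minimal cones is needed for this, and none is known for $N\geq4$. For area-minimizing hypercones with an isolated singularity, the phenomenon goes back to Hardt and Simon \cite{hs}.

There is also a statement with a hypothesis on the energy only. It should be compared with the bound $N-2$ of \cite{afh} for the points of zero energy density where $K$ is not a hypersurface.

\begin{cor}\label{dim}
Let $(u,K)$ be a reduced minimizer with gauge $h(t)\leq Ct^b$. The set of points $x\in K$ such that $\lim_{r\to0}\omega_2(x,r)=0$ and no blow-up of $K$ at $x$ is a simplex cone has Hausdorff dimension at most $N-4$. It is empty if $N=3$.
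\end{cor}

We do not claim that $\alpha_k$ is optimal for $k\geq4$, and our results say nothing about crack fronts.

The proof of Theorem \ref{main} does not use Taylor's theorem. The calibration of \cite{lm} provides a tilt excess for partitions, and we run De Giorgi's blow-up scheme on a single quantity: the sum of this excess, the energy of $u$, and the area of the holes and superfluous parts of $K$. The Lipschitz approximation across the junctions adapts Rockafellar's construction of convex potentials \cite{ro}. The linearized problem is solved by counting eigenvalues. As in \cite{d,le}, the holes of $K$ are closed with level sets of $u$.

Section 1 constructs the competitors. Section 2 proves the decay estimates, Theorem \ref{main} and Corollary \ref{dim}. Section 3 proves Theorems \ref{sharp} and \ref{converse}.

\section{Construction of competitors}

We rescale minimizers by $u\mapsto r^{-1/2}u(x+r\,\cdot)$. The energy in a ball of radius $r$ is at most $(C+h(r))r^d$, so $u$ is continuous off $K$ by Morrey's lemma. We use two facts from David's book \cite[Sections 37--38 and Chapter H]{d}. Suppose that $(u_n,K_n)$ are reduced minimizers whose gauges tend to $0$, and that $K_n\to K$ locally in Hausdorff distance. Then
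\begin{equation}\label{lsc}
\Ha(K\cap O)\leq\liminf\Ha(K_n\cap O)\quad\text{for every open set }O .
\end{equation}
If moreover $\int|\nabla u_n|^2\to0$ locally, then $(0,K)$ is a reduced minimizer with gauge $0$.

To check the separation condition for a competitor $(v,L)$ in $B$, we always proceed in the same way. We extend the map $x\mapsto$ (component of $\Omega\setminus K$ containing $x$), defined outside $B$, to a locally constant map on $\Omega\setminus L$.

\subsection{Partitions and their excess}

A partition is a finite family $E=(E_i)$ of disjoint sets of locally finite perimeter which cover almost all of an open set. Put $\Gamma_{ij}=\partial^*E_i\cap\partial^*E_j$ and $\partial E=\bigcup\Gamma_{ij}$, and let $\nu_{ij}$ be the unit normal to $\Gamma_{ij}$ pointing into $E_i$. When the labels are $0,\dots,k$ and $R\in O(N)$, define
$$e^R_E=\frac12\sum_{i<j}|\nu_{ij}-Rn_{ij}|^2\,\Ha\res\Gamma_{ij},\qquad e_E=e_E^{\id},\qquad\ex(x,r)=\min_R\frac{e^R_E(B(x,r))}{r^d}.$$
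The map $\chi_E=\sum p_i1_{E_i}$ satisfies $D\chi_E=\sum_{i<j}n_{ij}\otimes\nu_{ij}\,\Ha\res\Gamma_{ij}$, and therefore
\begin{equation}\label{cal}
e_E=\Ha\res\partial E-\dv\chi_E .
\end{equation}
In particular $\Ha(\partial E\cap B_r)\leq e_E(B_r)+Cr^d$. Also, a compactly supported change of $E$ modifies area and excess by the same amount. We shall often use that $n_{ij}\cdot p_l$ equals $\frac12$, $-\frac12$ or $0$ according as $l=i$, $l=j$ or $l\notin\{i,j\}$.

A partition is \emph{flat} if $E_i$ is the set where $p_i\cdot x+a_i$ is maximal, for some $a_i\in\R\cup\{-\infty\}$. It is a \emph{cone partition} with label set $I$ if $a_i=0$ for $i\in I$ and $a_i=-\infty$ otherwise. Its boundary is then a simplex cone of type $|I|-1$, or is empty if $|I|=1$. We keep the notation $V=(V_i)$ and $F_{ij}$ for cone partitions.

\begin{lem}\label{flat}
{\rm(i)} If $e_{E^n}(B)\to0$ for a ball $B$, a subsequence converges in $L^1(B)$ to a flat partition, and $\Ha\res\Gamma^n_{ij}\wto\Ha\res\Gamma_{ij}$.

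{\rm(ii)} There are $\delta_0,c_0>0$ with the following property. If $\ex(x,r)\leq\delta_0$ for all $r\leq2r_0$, and $E_i$ has upper density at least $1/(k+1)$ at $x$, then $|E_i\cap B(x,r)|\geq c_0r^N$ for $r\leq r_0$.
\end{lem}

\begin{proof}
By \eqref{cal} and lower semicontinuity, a subsequence converges to a partition of zero excess. For this partition $D\chi_E$ is symmetric and nonnegative. So $\chi_E$ is the gradient of a convex function, which is a maximum of functions $p_i\cdot x+a_i$. The interfaces converge because $D1_{E_i^n}=\sum_jn_{ij}\Ha\res\Gamma^n_{ij}+o(1)$ and the $n_{ij}$, $j\neq i$, are independent.

A flat chamber which contains $y\in B_1$ contains $y+V_i$, where $V_i$ is the chamber of $Z_k$. So it fills at least the fraction $2c=2^{-N}/(k+1)$ of $B_2$. By (i), for small $\delta_0$, if $E_i$ fills the fraction $c$ of $B(x,r)$ then it fills the fraction $c$ of $B(x,2r)$. Iterating from arbitrarily small radii gives (ii).
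\end{proof}

\subsection{The linearized problem}

Let $V$ be a cone partition. For a Lipschitz vector field $\xi$, put $\xi_{ij}=n_{ij}\cdot\xi$ on $F_{ij}$, and
$$\D(\xi;O)=\frac12\sum_{i<j}\int_{F_{ij}\cap O}|\nabla\xi_{ij}|^2,\qquad V[\xi]=(\id+\xi)(V).$$
The gradients are tangential, and $\D(\xi,\psi)$ denotes the associated bilinear form. Where $|D\xi|\leq\delta\leq\frac15$, the normal to the image of $F_{ij}$ is $n_{ij}-\nabla\xi_{ij}+O(\delta|\nabla\xi_{ij}|)$. Hence
\begin{equation}\label{lin}
e_{V[\xi]}\big((\id+\xi)(O)\big)=(1+O(\delta))\,\D(\xi;O).
\end{equation}

Let $\mathcal X(B_r)$ be the closure in $\bigoplus H^1(F_{ij}\cap B_r)$ of the families $(\xi_{ij})$ coming from Lipschitz fields. Its elements satisfy $\xi_{ij}+\xi_{jl}+\xi_{li}=0$ on $F_{ij}\cap F_{jl}$. By the Poincar\'e and trace inequalities, the mean values on the faces satisfy the same relation up to an error controlled by $\D$. Therefore
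\begin{equation}\label{poinc}
\min_{v\in\R^N}\sum_{i<j}\int_{F_{ij}\cap B_r}|\xi_{ij}-n_{ij}\cdot v|^2\leq Cr^2\D(\xi;B_r).
\end{equation}

We call $\xi\in\mathcal X(B_r)$ a \emph{Jacobi field} if $\D(\xi,\psi)=0$ for all Lipschitz $\psi$ with compact support in $B_r$. The \emph{rigid fields} $v+Ax$, with $A$ skew-symmetric, are Jacobi fields. Indeed, along a triple junction their three conormal derivatives agree, while the three components of $\psi$ add up to zero.

\begin{lem}\label{spec}
Let $V$ be of type $k$.

{\rm(i)} Every Jacobi field in $B_1$ is a sum of homogeneous Jacobi fields. Their degrees lie in a discrete subset of $[0,\infty)$, and they are $\D$-orthogonal in each $B_r$. We have $\alpha_k>0$, and the terms of degree less than $1+\alpha_k$ are rigid.

{\rm(ii)} If $k=3$, the degree $1+\alpha_3$ occurs, and each Jacobi field of this degree comes from a homogeneous, locally Lipschitz vector field.

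{\rm(iii)} If $w\in H^1(V_i\cap B_1)$ is harmonic with Neumann condition on $\partial V_i$, then $\int_{V_i\cap B_\theta}|\nabla w|^2\leq\theta^N\int_{V_i\cap B_1}|\nabla w|^2$ for $\theta\leq1$.
\end{lem}

\begin{proof}
The first nonzero Neumann eigenvalue of a convex domain of $S^n$ is at least $n$, and it is larger than $n$ if the diameter is less than $\pi$. This is the Lichnerowicz--Obata theorem; see \cite{es}, and \cite{ke} for nonsmooth domains. It gives $\mu_k>1$, since $F_{01}\cap\R^k$ contains no line. It also gives (iii), by expansion in homogeneous harmonic functions.

Consider the space defined like $\mathcal X$, but on the unit sphere. It embeds compactly in $L^2$, so its Dirichlet form has a basis of eigenfunctions $\varphi_l$, with eigenvalues $\lambda_l(\lambda_l+d-2)$ and $\lambda_l\geq0$. Testing a Jacobi field with $a(|x|)\varphi_l$ gives an Euler equation for its coefficient on $\varphi_l$. The solutions of finite energy are the multiples of $|x|^{\lambda_l}$. This proves the expansion.

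Next we show that a homogeneous Jacobi field of degree less than $1+\alpha_k$ is rigid if it depends only on the variables of $\R^k$. For $k=1$ it is constant. For $k=2$ it is affine on each of three rays, with equal slopes and compatible values at $0$, so it is rigid. For $k\geq3$, averaging in the other variables reduces us to $N=k$. The link then has $M=k(k+1)/2$ connected faces. Every subspace of dimension $M+1$ contains a nonzero element with zero mean on each face. By the min-max principle, at most $M$ degrees, counted with multiplicity, are smaller than $\mu_k$. But translations and rotations already provide $k+k(k-1)/2=M$ independent fields of degree $0$ or $1$. (If $n_{ij}\cdot Ax=0$ on every $F_{ij}$, then $An_{ij}=0$ for all $i,j$, so $A=0$.) Hence there are no others.

Now let $\xi$ be any Jacobi field of degree $\lambda<2$, and let $\tau\perp\R^k$ be a unit vector. By difference quotients and Caccioppoli's inequality, $\partial_\tau\xi$ is a Jacobi field of degree $\lambda-1$. If $\lambda<1$ it vanishes, so $\xi$ is a translation by the previous paragraph. If $1\leq\lambda<2$, it follows that $\partial_\tau\xi$ is a translation $v\in\R^k$, which is zero unless $\lambda=1$. In that case we subtract the rigid field $(\tau\cdot x)v-(v\cdot x)\tau$. So, modulo rigid fields, $\xi$ depends only on the variables of $\R^k$. This proves (i).

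Let $k=3$. The faces are sectors of angle $\ell=\arccos(-1/3)$, times $\R^{N-3}$. For three consecutive labels $l,i,j$ of the cycle $0,1,2,3$, put $\xi_{ij}=\rho^{\pi/\ell}\cos(\pi\vartheta/\ell)$, where $(\rho,\vartheta)$ are polar coordinates in the sector and $\vartheta=0$ on $F_{li}\cap F_{ij}$. Put $\xi_{02}=\xi_{13}=0$. On each junction the values add up to zero and the conormal derivatives vanish. This gives a Jacobi field of degree $\pi/\ell$, once we know that it comes from a vector field.

This field, like every Jacobi field of the same degree, is smooth on each of the six arcs of the link in $S^2$. Its three values at a vertex are the normal components of a single vector. Interpolate the tangential components of these vectors along the arcs, and extend to a Lipschitz field on $S^2$ and then by homogeneity. This proves (ii).
\end{proof}

\subsection{Lipschitz approximation}

\begin{lem}\label{lip}
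Let $E^n$ be partitions of $B_{40}$ which converge in $L^1$ to a cone partition $V$. Assume $e_{E^n}(B_{40})\leq X_n$, where $0<X_n\to0$. For large $n$ there are fields $\xi_n\to0$ uniformly, with $\Lip\xi_n\leq\frac1{10}$, such that the following holds.

{\rm(i)} In $B_3$, the partitions $E^n$ and $V[\xi_n]$ agree outside a set of volume $CX_n^{N/d}$, and their oriented interfaces agree outside a set of $\Ha$-measure $CX_n$. Moreover $\D(\xi_n;B_2)\leq CX_n$.

{\rm(ii)} Along a subsequence, there are vectors $v_n\to0$ and $\xi\in\mathcal X(B_2)$ such that $(\xi_n-v_n)/\sqrt{X_n}\to\xi$ weakly in $\mathcal X(B_2)$ and strongly in $L^2$, and such that, in $B_2$,
\begin{equation}\label{tilt}
X_n^{-1/2}(\nu_{ij}-n_{ij})\,\Ha\res\Gamma^n_{ij}\wto-\nabla\xi_{ij}\,\Ha\res F_{ij}.
\end{equation}

{\rm(iii)} Every weak limit of $e_{E^n}/X_n$ is at least $\D(\xi;\cdot)$. Suppose that $e_{E^n}(B)/X_n\to\D(\xi;B)$ for a ball $B\Subset B_2$, and that $(R_n-\id)/\sqrt{X_n}\to A$. Then $e^{R_n}_{E^n}(B)/X_n\to\D(\xi-Ax;B)$.
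\end{lem}

\begin{proof}
We drop the index $n$ where possible. Let $I$ be the label set of $V$, and $U_0(x)=\max_{i\in I}p_i\cdot x$. We fix $\eta_0>0$ small, and then $\delta>0$ small depending on $\eta_0$.

Call $x\in B_4$ \emph{good} if $e_E(B(x,r))\leq\delta r^d$ for all $r\leq32$. Let $\mathcal G$ be the set of pairs $(x,i)$ such that $x$ is good and $E_i$ has upper density at least $1/(k+1)$ at $x$. Each good point belongs to such a pair. By Lemma \ref{flat}(ii) and the $L^1$ convergence, only labels in $I$ occur in $\mathcal G$ for large $n$, and
$$s_n:=\sup_{(x,i)\in\mathcal G}\big(U_0(x)-p_i\cdot x\big)\to0 .$$

\emph{Step 1: chains.} For a chain $\gamma=((x_0,i_0),\dots,(x_m,i_m))$ in $\mathcal G$, put
$$S(\gamma)=\sum_{t<m}p_{i_t}\cdot(x_{t+1}-x_t),\qquad|\gamma|=\sum_{t<m}|x_{t+1}-x_t|.$$
If $i_m=i_0$, we call $\gamma$ a loop, with defect $S(\gamma)-p_{i_0}\cdot(x_m-x_0)$. We claim that a loop which uses $q$ labels has defect at most $q\eta_0|\gamma|$.

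First, a loop with at most $2k+4$ points has defect at most $\eta_0|\gamma|$. Otherwise, let $\delta\to0$ and rescale the offending loops to diameter $1$. By Lemma \ref{flat}, we obtain a flat partition and a loop of positive defect, each point of which lies in the closed chamber with its label. The $p_{i_t}$ are then subgradients at $x_t$ of one convex function. This forces the defect to be nonpositive, a contradiction.

Any chain can be \emph{shortened} as follows. Replace the stretch between the first and the last occurrence of the first label by a single step, then do the same with the next label, and so on. The result has the same endpoints, is no longer than the original, and uses each label at most twice. The value of $S$ drops by the sum of the defects of the removed loops.

We now prove the claim by induction on $q$; the defect is zero if $q=1$. Defects add when a loop is cut at the occurrences of $i_0$, so we may assume that $i_0$ occurs only at the ends. Shortening the interior of the loop lowers $S$ by at most $(q-1)\eta_0|\gamma|$, and leaves a loop with at most $2k+4$ points. The claim follows.

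Put $\eta_1=(k+1)\eta_0$. For $(x,i)\in\mathcal G$ we have $p_i\cdot(y-x)\leq U_0(y)-U_0(x)+s_n$ for all $y$. So shortening an arbitrary chain gives
\begin{equation}\label{chain}
S(\gamma)-\eta_1|\gamma|\leq U_0(x_m)-U_0(x_0)+Cs_n .
\end{equation}

\emph{Step 2: the approximation.} For $i\in I$, let $f_i(x)$ be the positive part of
$$\sup\big\{U_0(x_0)+S(\gamma)-\eta_1|\gamma|-p_i\cdot x_m-\eta_1|x-x_m|\ :\ \gamma\text{ a chain with }i_m=i\big\}.$$
The function $f_i$ is $\eta_1$-Lipschitz, and $0\leq f_i\leq Cs_n$ by \eqref{chain}. Let $(x,i)\in\mathcal G$. Using the one-point chain $(x,i)$, and appending $(x,i)$ to the chains that end with label $j$, we get
$$p_i\cdot x+f_i(x)\geq p_j\cdot x+f_j(x)\qquad\text{for all }j\in I.$$
Let $f$ be the field with values in $\operatorname{span}\{n_{ij}:i,j\in I\}$ such that $n_{ij}\cdot f=f_i-f_j$. Put $\xi_n=(\id+f)^{-1}-\id$. For small $\eta_0$ we have $\Lip\xi_n\leq\frac1{10}$. The last inequality says that $E$ and $V[\xi_n]$ agree at almost every good point.

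\emph{Step 3: the bad set.} For a bad point, the radii which violate the definition are at most $(X_n/\delta)^{1/d}$. Choose one larger than half their supremum. Vitali's lemma gives disjoint balls $B^l$, of radii $r_l$, such that the $5B^l$ cover the bad points and
$$e_E(B^l)>\delta r_l^d,\qquad e_E(10B^l)\leq\delta(10r_l)^d .$$
So $\sum r_l^d\leq CX_n$. The set $G=\bigcup10B^l$ has volume at most $CX_n^{N/d}$, and both boundaries have area at most $CX_n$ in $G$.

For $x\notin G$, the volume of $B(x,r)\cap\bigcup5B^l$ is at most $Cr\,e_E(G\cap B(x,3r))$. This is $o(r^N)$ for $\Ha$-almost every such $x$. The two partitions have the same blow-ups at these points. Together with \eqref{lin}, this proves (i).

\emph{Step 4: the limit.} The existence of $v_n$ and $\xi$ follows from \eqref{poinc}. Over a compact subset of the relative interior of $F_{ij}$, the face of $V[\xi_n]$ is the graph of a function $q_n$. This function is $(\xi_n)_{ij}$ composed with uniformly bi-Lipschitz maps which tend to the identity. Hence $\nabla q_n/\sqrt{X_n}\wto\nabla\xi_{ij}$. On the graph, $(\nu_{ij}-n_{ij})\Ha$ is $(-\nabla q_n+O(|\nabla q_n|^2))\,dx$. With (i), this gives \eqref{tilt} there. The limit has no other mass, by the Cauchy--Schwarz inequality and $\Ha\res\Gamma^n_{ij}\wto\Ha\res F_{ij}$.

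The first assertion of (iii) follows from \eqref{tilt} by convexity. For the second, expand the square in $e^{R_n}$ and use $\nabla(n_{ij}\cdot Ax)=-An_{ij}$.
\end{proof}

\subsection{Separation and control of the jump}

The set $\partial E\setminus K$ represents the holes of $K$. We say that $E$ is \emph{adapted} to $K$ in a ball if no compactly supported change of $E$ in this ball decreases $\Ha(\partial E\setminus K)$. Put
$$m^R=|\nabla u|^2dx+\Ha\res(K\triangle\partial E)+e^R_E,\qquad m=m^{\id},\qquad\E(x,r)=\min_R\frac{m^R(B(x,r))}{r^d}.$$

Two operations will each be used twice. In both, we are given components $\Omega_i$ of $\Omega\setminus K$ and numbers $c_i$.

\emph{Opening a hole.} Suppose that in $B(z,2s)$ the set $L$ of a competitor $(v,L)$ is a flat disc through $z$, whose two sides are assigned the same component $\Omega_i=\Omega_j$. We remove the part of the disc in $B(z,s)$, and interpolate between $v$ and the constant $c_i$ in $B(z,2s)\setminus B(z,s)$. The result is again a competitor. We gain a fixed multiple of $s^d$ in area, and we pay at most $C\int_{B(z,2s)}(|\nabla v|^2+s^{-2}|v-c_i|^2)$.

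\emph{Closing the holes.} Suppose that for some $\kappa>0$,
\begin{equation}\label{jump}
|c_i-c_j|\geq2\kappa\quad\text{whenever }i\neq j\text{ and }\Omega_i=\Omega_j .
\end{equation}
Put $P_i=\{x\in\Omega_i:|u(x)-c_i|<\kappa/2\}$. Then every ball $B\Subset\Omega$ has a partition $\hat E$ such that
\begin{equation}\label{close}
\hat E_i\supset P_i\cap B,\qquad\Ha(\partial\hat E\cap B\setminus K)\leq\frac C\kappa\int_{B\setminus\bigcup P_i}|\nabla u| .
\end{equation}
Indeed, take the disjoint sets $\{x\in\Omega_i:|u-c_i|<s\}$, with $s\in(\kappa/2,\kappa)$ chosen by the coarea formula, and add the rest of $B$ to one of them.

\begin{lem}\label{start}
For each $\varepsilon_0>0$ there are $\rho,\varepsilon>0$ with the following property. If $(u,K)$ is a reduced minimizer in $\Omega\supset B_1$ and $D_{0,1}(K,Z_k)+h(1)\leq\varepsilon$, there is a partition $E$, adapted in $B_\rho$, such that
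$$\rho^{-d}m(B_\rho)+\rho^{-N}\sum_i|(E_i\triangle V_i)\cap B_\rho|\leq\varepsilon_0 .$$
\end{lem}

\begin{proof}
Consider a sequence $(u_n,K_n)$ for which $\varepsilon\to0$, and write $Z=Z_k$. We pass to subsequences freely. Let $\Omega_i^n$ be the component which contains the points of $V_i\cap B_1$ far from $Z$. For suitable constants $c_i^n$, the functions $u_n-c_i^n$ converge weakly in $H^1_{loc}(V_i\cap B_1)$ to some $w_i$. The measures $|\nabla u_n|^2dx+\Ha\res K_n$ converge to some $\mu$. By \eqref{lsc}, $\mu\geq\sum|\nabla w_i|^2dx+\Ha\res Z$.

Take $t<1$ with $\mu(\partial B_t)=0$, small numbers $s,\tau>0$, and Lipschitz functions $w_i'$. Let $\mathcal A=\overline B_{t+s}\setminus B_t$ and $T=\{x\in\mathcal A:\dist(x,Z)\leq\tau\}$. Define
$$L=(K_n\setminus B_{t+s})\cup\partial T\cup(Z\cap\overline B_t).$$
Let $v=c_i^n+w_i'$ on $V_i\cap B_t$ and $v=0$ in $T$. On $V_i\cap\mathcal A\setminus T$, interpolate between $c_i^n+w'_i$ and $u_n$ with a radial cutoff. For large $n$ this is a competitor: assign $\Omega_i^n$ to $V_i\cap B_{t+s}\setminus T$. Letting $n\to\infty$ and then $\tau\to0$, we get
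$$\mu(B_t)\leq\Ha(Z\cap B_t)+\sum_i\int_{V_i\cap B_t}|\nabla w_i'|^2+Cs+C\mu(\mathcal A)+C\sum_i\int_{V_i\cap\mathcal A}\Big(|\nabla w_i'|^2+\frac{|w_i-w_i'|^2}{s^2}\Big).$$
By density this holds for $w_i'\in H^1$. Take $w_i'=w_i$ outside a compact subset of $B_t$, and let $s\to0$. It follows that $\mu=\sum|\nabla w_i|^2dx+\Ha\res Z$, and that $w_i$ is harmonic with Neumann condition. By Lemma \ref{spec}(iii), after changing $c_i^n$ by a constant,
$$\int_{V_i\cap B_\rho}\big(|\nabla w_i|^2+\rho^{-2}w_i^2\big)\leq C\rho^N\qquad(\rho\leq\tfrac12).$$
Here and below the constants depend only on $N$.

Suppose that $\Omega_i^n=\Omega_j^n$ along a subsequence. In the competitor above, open a hole in $F_{ij}\cap B_\rho$ of radius comparable to $\rho$. Taking the same limits, with $w'\to w$, gives
$$\rho^d\leq C\rho^N+C\rho^{N-2}\liminf|c_i^n-c_j^n|^2 .$$
One small value of $\rho$ now gives \eqref{jump}, with $\kappa=\kappa(N)$. Thus for every small $\rho$, \eqref{close} provides partitions $\hat E^n$ of $B_{3\rho}$ such that, for large $n$,
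$$\int_{B_{3\rho}}|\nabla u_n|^2+\Ha(\partial\hat E^n\setminus K_n)\leq C\rho^N,\qquad\sum_i|(\hat E^n_i\triangle V_i)\cap B_{3\rho}|\leq C\rho^{N+2}.$$

Suppose now that the lemma fails for some $\varepsilon_0$. Apply the above to a sequence of counterexamples for each $\rho=1/l$, rescale $B_\rho$ to $B_1$, and take a diagonal sequence. We obtain counterexamples such that, in $B_3$,
$$K_n\to Z,\quad\Ha\res K_n\wto\Ha\res Z,\quad\int|\nabla u_n|^2\to0,\quad\hat E^n\to V,\quad\Ha(\partial\hat E^n\setminus K_n)\to0 .$$
Let $E^n$ minimize $\Ha(\partial E\setminus K_n)$ among the partitions of $B_3$ equal to $\hat E^n$ outside $B_2$. It exists by compactness and lower semicontinuity, and it is adapted in $B_1$. Any limit of $E^n$ is locally constant off $Z$ and equals $V$ outside $B_2$, so $E^n\to V$. Finally, by \eqref{cal},
$$e_{E^n}+\Ha\res(K_n\triangle\partial E^n)=\Ha\res K_n+2\Ha\res(\partial E^n\setminus K_n)-\dv\chi_{E^n}\wto\Ha\res Z-\dv\chi_V=0 .$$
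This is a contradiction.
\end{proof}

\subsection{Comparison with the linearized problem}

\begin{prop}\label{blow}
Let $(u_n,K_n)$ be minimizers in $\Omega_n\supset B_{40}$, with gauges $h_n$. Let $E^n$ be adapted to $K_n$ in $B_{40}$ and converge to a cone partition $V$. Assume $m_n(B_{40})\leq X_n\to0$ and $h_n(1)=o(X_n)$. Then, along a subsequence, the field $\xi$ of Lemma \ref{lip} is a Jacobi field in $B_1$, and there are Neumann harmonic functions $w_i$ on $V_i\cap B_1$ such that, in $B_1$,
$$\frac{e_{E^n}}{X_n}\wto\D(\xi;\cdot),\qquad\frac{m_n}{X_n}\wto\D(\xi;\cdot)+\sum_i|\nabla w_i|^2dx .$$
\end{prop}

\begin{proof}
\emph{Step 1: the function.} We again drop the index $n$. The domains $U_i=(\id+\xi_n)(V_i\cap B_2)$ are uniformly bi-Lipschitz to a ball, and $\Ha(K\cap U_i)\leq CX$ by Lemma \ref{lip}(i). By the relative isoperimetric inequality, one component $\Omega_i$ of $\Omega\setminus K$ contains all of $U_i$ except a volume $CX^{N/d}$.

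The Poincar\'e inequality in $SBV$ (\cite{dcl}, \cite[Theorem 4.14]{afp}) gives an open interval $I_i$ and a number $c_i\in I_i$ such that the truncation $\bar u_i$ of $u$ to $\overline{I_i}$ satisfies
\begin{equation}\label{sbv}
|\{u\notin I_i\}\cap U_i|\leq CX^{N/d},\qquad\|\bar u_i-c_i\|_{L^{2N/(N-2)}(U_i)}\leq C\sqrt X .
\end{equation}
By compactness and lower semicontinuity in $SBV$ \cite[Proposition 7.5]{afp}, the functions $(\bar u_i\circ(\id+\xi_n)-c_i)/\sqrt X$ converge in $L^2$ to some $w_i\in H^1(V_i\cap B_2)$. Moreover, weak limits of $|\nabla u|^2dx/X$ are at least $\sum|\nabla w_i|^2dx$.

The set $O=\bigcup_i\{x\in U_i\cap\Omega_i:u(x)\in I_i\}$ is open, because $u$ is continuous off $K$, and $|B_1\setminus O|=o(X)$. Let $\mu$ be a weak limit of $m/X$. Let $\sigma$ be a weak limit of the bounded measures $X^{-1}\big(m+\Ha\res(K\setminus\partial V[\xi_n])+\D(\xi_n;\cdot)\big)$.

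\emph{Step 2: the competitor.} Fix $t<1$ with $\sigma(\partial B_t)=0$, a small $s>0$, a Lipschitz field $\psi$ and Lipschitz functions $w_i'$. Choose $t_n\in(t+2s,t+3s)$ such that, on the boundary of $B'=B_{t_n}$, the complement of $O$ and the set where $E\neq V[\xi_n]$ have $\Ha$-measure $o(X)$.

Take cutoffs with gradients at most $C/s$ such that $\zeta_1=1$ on $B_{t-s}$, $\zeta_1=0$ outside $B_t$, $\zeta_2=1$ on $B_{t+s}$, and $\zeta_2=0$ outside $B_{t+2s}$. Put
$$\xi'=(1-\zeta_1)\xi_n+\zeta_1(v_n+\sqrt X\psi).$$
For large $n$ we have $\Lip\xi'\leq\frac15$, and $V[\xi']=V[\xi_n]$ outside $B_{t+s/2}$. Define
$$L=(K\setminus B_{t+s})\cup(\overline{\partial V[\xi']}\cap\overline{B'})\cup(\partial B'\setminus O).$$
Let $v=u$ outside $B'$, and $v=\zeta_2(c_i+\sqrt Xw_i')+(1-\zeta_2)\bar u_i$ on $V[\xi']_i\cap B'$. The set $L$ is closed, and $v=u$ near each point of $O\cap\partial B'$. Assigning $\Omega_i$ to $V[\xi']_i\cap B'$ shows that $(v,L)$ is a competitor in $B_1$.

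By \eqref{cal} and the choice of $t_n$,
$$\Ha(\partial V[\xi']\cap B')-\Ha(\partial E\cap B')=e_{V[\xi']}(B')-e_E(B')+o(X).$$
Put $\mathcal A=\overline B_{t+4s}\setminus B_{t-2s}$. Minimality then gives
\begin{equation}\label{comp}
m(B')-2\Ha(\partial E\cap B'\setminus K)\leq\int_{B'}|\nabla v|^2+e_{V[\xi']}(B')+\Ha(K\cap\mathcal A\setminus\partial V[\xi_n])+o(X).
\end{equation}

\emph{Step 3: the holes are negligible.} Take $\psi=0$ and $w_i'=0$. All terms of \eqref{comp} are then $O(X)$. Near the origin, the competitor is a translate of the cone, with $v=c_i$ in the chambers. If $\Omega_i=\Omega_j$, opening a hole of fixed size gains a fixed amount and costs $C|c_i-c_j|^2$. So \eqref{jump} holds for large $n$, with a fixed $\kappa$.

By \eqref{sbv} and Chebyshev's inequality, $|U_i\setminus P_i|\leq CX^{N/d}+CX^{N/(N-2)}=o(X)$. Hence the partition $\hat E$ of $B_1$ given by \eqref{close} differs from $E$ on a volume $o(X)$, and
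$$\Ha(\partial\hat E\cap B_1\setminus K)\leq C\,\Big|B_1\setminus\bigcup P_i\Big|^{1/2}X^{1/2}=o(X).$$
Glue $\hat E$ to $E$ along a sphere on which they differ by a measure $o(X)$. Since $E$ is adapted, we obtain $\Ha(\partial E\cap B_\rho\setminus K)=o(X)$ for every $\rho<1$.

\emph{Step 4: the limit.} Divide \eqref{comp} by $X$ and use \eqref{lin}, noting that $|D\xi'|\to0$ in $B_{t-s}$. This gives
\begin{align*}
\mu(B_t)\leq{}&\D(\psi;B_t)+\sum_i\int_{V_i\cap B_t}|\nabla w_i'|^2+C\Big(\sigma(\mathcal A)+\D(\psi;\mathcal A)+\sum_i\int_{V_i\cap\mathcal A}|\nabla w_i'|^2\Big)\\
&+\frac C{s^2}\Big(\sum_{i<j}\int_{F_{ij}\cap\mathcal A}|\xi_{ij}-\psi_{ij}|^2+\sum_i\int_{V_i\cap\mathcal A}|w_i-w_i'|^2\Big).
\end{align*}
By density this holds for $\psi\in\mathcal X(B_2)$ and $w_i'\in H^1$. Take $(\psi,w')=(\xi,w)$ outside a compact subset of $B_t$, and let $s\to0$. Only the first two terms remain on the right. On the other hand, $\mu\geq\D(\xi;\cdot)+\sum|\nabla w_i|^2dx$ by Step 1 and Lemma \ref{lip}(iii). So this last inequality is an equality, and $\xi$ and the $w_i$ minimize their respective energies. The proposition follows.
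\end{proof}

\section{Decay estimates and regularity}

\subsection{Decay of the total excess}

\begin{prop}\label{decay}
Let $0<\alpha<\min(\alpha_k,\frac12)$. There are $\varepsilon_1,C>0$ with the following property. Let $(u,K)$ be a reduced minimizer, and let $E$ be adapted in $B_1$. Suppose that $\E(0,1)\leq\varepsilon_0\leq\varepsilon_1$ and $h(t)\leq\varepsilon_0t^{2\alpha}$ for $t\leq1$. Then
$$\E(y,r)\leq C\varepsilon_0r^{2\alpha}\qquad\text{for }y\in B_{1/2},\ r\leq\tfrac12 .$$
In $B_{1/2}$, the set $K\triangle\partial E$ is $\Ha$-null and $K$ is the support of $\Ha\res\partial E$.
\end{prop}

\begin{proof}
We claim that there is $\delta>0$ such that, if $\E(y,r)\leq\delta$ and $h(r)\leq\delta\E(y,r)$, then $\E(y,\theta r)\leq\theta^{2\alpha}\E(y,r)$ for some $\theta\in[\delta,\frac12]$.

Otherwise, take counterexamples with $\delta\to0$, rescaled to $B_1$ and rotated so that $\E_n(0,1)=m_n(B_1)$. By Lemma \ref{flat}, the partitions converge to a flat partition. In some ball $B_{40\rho}$, this limit is a cone partition of type $j\leq k$. Apply Proposition \ref{blow} at scale $\rho$. Let $Ax$ be the term of degree $1$ of $\xi$, and use the rotations $\exp(\sqrt{X_n}A)$. Since $\alpha_j\geq\alpha_k$, Lemmas \ref{lip}(iii) and \ref{spec} give
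$$\limsup_n\frac{\E_n(0,\theta\rho)}{\E_n(0,1)}\leq\rho^{-d}\big(\theta^{2\alpha_k}+\theta\big)\qquad(\theta<1).$$
For small $\theta$ the right side is less than $(\theta\rho)^{2\alpha}$. This proves the claim.

Now start from $r_0=\frac12$. If $h(r_l)\leq\delta\E(y,r_l)$, take $r_{l+1}=\theta r_l$ as in the claim. Otherwise take $r_{l+1}=r_l/2$, so that $\E(y,r_{l+1})\leq2^d\delta^{-1}h(r_l)$. By induction $\E(y,r_l)\leq C\varepsilon_0r_l^{2\alpha}$, which stays below $\delta$ if $\varepsilon_1$ is small. Consecutive radii are comparable, so the estimate holds for all $r$.

The set $K\triangle\partial E$ has finite measure and has density zero at every point of $B_{1/2}$, so it is null there. The last assertion follows because $K$ is reduced.
\end{proof}

\subsection{Construction of the diffeomorphism}

\begin{prop}\label{param}
Let $0<\alpha<1$. There is $c_1>0$, and for each $\eta>0$ there is $\tau>0$, with the following property. Let $V$ be the partition of type $k$, and let $E$ be a partition of $B_1$ such that
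$$e_E(B_1)+\sum_i|(E_i\triangle V_i)\cap B_1|\leq\tau^2,\qquad\ex(y,r)\leq\tau^2r^{2\alpha}\quad(y\in B_{1/2},\ r\leq\tfrac12).$$
Then there are functions $G_i$ with $\|G_i-p_i\cdot x\|_{C^{1,\alpha}(\R^N)}\leq\eta$ such that, almost everywhere in $B_{c_1}$, $E_i$ is the set where $G_i$ is maximal. For each $y\in B_{c_1}$ there is $R\in O(N)$ such that $\nabla(G_i-G_j)(y)=Rn_{ij}$ for all labels $i,j$ which are maximal at $y$.
\end{prop}

\begin{proof}
Let $T_i$ be the support of $1_{E_i}$, and $T_{ij}=T_i\cap T_j$. We work in a ball about $0$ whose radius is reduced finitely many times, by factors depending only on $N$. Lemma \ref{flat}(ii) holds at the density points of $E_i$, hence at all points of $T_i$. In particular $T_i$ tends to $\overline V_i$ as $\tau\to0$.

\emph{Step 1: normals.} There is $\Lambda=\Lambda(N)$ such that
\begin{equation}\label{nondeg}
\Ha(\Gamma_{ij}\cap B(z,\Lambda r))\geq r^d/C\quad\text{if $T_i$ and $T_j$ both meet }B(z,r).
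\end{equation}
By Lemma \ref{flat}, it is enough to check this for flat partitions, with $z=0$ and $r=1$. There $|a_i-a_j|\leq C$ and $a_l\leq a_i+C$ for all $l$. After a bounded translation in the direction $p_i+p_j$, the labels $i$ and $j$ dominate all the others, and \eqref{nondeg} follows.

Let $R(z,r)$ be an optimal rotation for $\ex(z,\Lambda r)$. By \eqref{nondeg}, the vector $R(z,r)n_{ij}$ changes by at most $C\tau r^\alpha$ between nested balls of comparable radii that meet $T_i$ and $T_j$. Summing over dyadic scales, we see that $\nu_{ij}(y):=\lim_{r\to0}R(y,r)n_{ij}$ exists for $y\in T_{ij}$. It is the normal almost everywhere on $\Gamma_{ij}$, and
\begin{equation}\label{normal}
|\nu_{ij}(y)-R(z,r)n_{ij}|\leq C\tau r^\alpha\quad(y\in T_{ij}\cap B(z,r)),\qquad|\nu_{ij}(y)-n_{ij}|\leq C\tau .
\end{equation}

\emph{Step 2: heights.} Fix $B(z,r)$, and rotate so that $R(z,Cr)=\id$ for a large constant $C$. We claim that
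\begin{equation}\label{height}
n_{ij}\cdot(y-y')\geq-C\tau r^{1+\alpha}\qquad\text{for }y\in T_i,\ y'\in T_j\text{ in }B(z,r),
\end{equation}
and likewise in any fixed multiple of this ball. By \eqref{normal}, $1_{E_i}$ is nondecreasing in all directions $v$ such that $n_{il}\cdot v>C\tau r^\alpha|v|$ for every $l\neq i$. These directions form an open cone. So, for such $v$, the set $E_i$ has full measure near $y+v$ whenever $y\in T_i$. If \eqref{height} failed, the vectors
$$v=\tfrac12(y'-y)+8r(p_i+p_j),\qquad v'=\tfrac12(y-y')+8r(p_i+p_j)$$
would be such directions, for $i$ and for $j$ respectively. This is absurd, because $y+v=y'+v'$.

For $y\in T_{ij}$ put $\ell^y_{ij}(x)=\nu_{ij}(y)\cdot(x-y)$. By \eqref{normal} and \eqref{height}, any two of these functions, based at points of $B(z,r)$, differ by at most $C\tau r^{1+\alpha}$ on $B(z,r)$. We claim also that, for $y\in T_{ij}$, $y'\in T_{jl}$ and $y''\in T_{li}$ in $B(z,r)$,
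\begin{equation}\label{triple}
|\ell^y_{ij}+\ell^{y'}_{jl}+\ell^{y''}_{li}|\leq C\tau r^{1+\alpha}\quad\text{on }B(z,r).
\end{equation}
Indeed, we may replace the three normals by $n_{ij},n_{jl},n_{li}$. The sum is then a constant $3a$. Choose $x\in B(z,Cr)$, far enough in the direction $p_i+p_j+p_l$, at which all three functions equal $a$. By \eqref{height}, $x$ cannot lie in $T_q$ for $q\notin\{i,j,l\}$. If, say, $x\in T_i$, then \eqref{height} with $y\in T_j$ and with $y''\in T_l$ bounds $a$ from both sides. This proves \eqref{triple}.

\emph{Step 3: Whitney extension.} Put $G_0=p_0\cdot x$. We construct $G_q$ by induction, so that $G_q-G_j$ has the first-order jet $\ell^y_{qj}$ at each $y\in T_{qj}$, $j<q$. This prescribes the jet of $G_q$ on $\bigcup_{j<q}T_{qj}$.

We check Whitney's condition for $y\in T_{qj}$ and $y'\in T_{ql}$, at any scale $r\geq|y-y'|$. If $j=l$, it follows from Step 2. If $j\neq l$, then \eqref{nondeg} gives $y''\in T_{jl}$ within $Cr$ of $y$. By induction $G_j-G_l=\ell^{y''}_{jl}+o(1)r^{1+\alpha}$ near $y''$, where $o(1)\to0$ as $\tau\to0$. The condition then follows from \eqref{triple}, with constant $o(1)$. The prescribed jets of $G_q-p_q\cdot x$ are also $o(1)$, by \eqref{normal} and because $T_{qj}$ is close to $F_{qj}$. Whitney's theorem gives $G_q$, with $\|G_q-p_q\cdot x\|_{C^{1,\alpha}}=o(1)$.

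\emph{Step 4: the chambers.} The function $U$ equal to $G_i$ on $T_i$ is well defined and Lipschitz. The derivative of $U-G_l$ in the direction $p_l$ is $0$ on $E_l$, and is $-\frac12+o(1)$ on the other chambers. For $y\in B_{c_1}$, the point $y+Cc_1p_l$ lies in $T_l$, where $U-G_l=0$. Hence $U\geq G_l$ in $B_{c_1}$. So $G_i$ is maximal on $T_i$, and ties occur only on a null set. For the last assertion, take a limit of $R(y,r)$ as $r\to0$.
\end{proof}

Let $f$ be the $\R^k$-valued field such that $n_{ij}\cdot(x+f(x))=G_i(x)-G_j(x)$. For small $\eta$, the map $\phi=(\id+f)^{-1}$ is a diffeomorphism with $\|\phi-\id\|_{C^{1,\alpha}}\leq C\eta$, and $E=\phi(V)$ in $B_{c_1}$. This will be the diffeomorphism of Theorem \ref{main}.

\subsection{Improvement of the exponent}

Proposition \ref{decay} stops at the exponent $\frac12$ because it counts the whole energy of $u$ as an error. Once $K$ is parametrized we can compare with small deformations, which change this energy much less.

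Suppose that $\omega_2(y,r)\leq r^{2\alpha_0}$, where $\alpha_0<\frac12$, and that $h(r)\leq r^b$. Let $\Theta$ be a map equal to the identity outside $B=B(y,r)$, with $\Lip(\Theta-\id)\leq\delta\leq\frac12$. The competitor $(u\circ\Theta^{-1},\Theta(K))$ gives
\begin{equation}\label{def}
\Ha(K\cap B)\leq\Ha(\Theta(K)\cap B)+Cr^d(\delta r^{2\alpha_0}+r^b).
\end{equation}
For minimizers of $J$ the term $r^b$ can be dropped, and we then put $b=\infty$. Indeed, in the original variables $|u|\leq\|g\|_\infty$, so the fidelity term changes by at most
$$C\|g\|_\infty\,\delta r\,|Du|(B)\leq C\delta r^d\big(\|g\|_\infty r^{3/2}+\|g\|_\infty^2r\big).$$
Under the hypotheses of Theorem \ref{main}, this becomes at most $C\delta r^{d+1}$ after rescaling.

\begin{prop}\label{better}
Suppose that the conclusion of Proposition \ref{param} holds in $B_1$, with exponent $\alpha$ and with $\eta$ small, that $K=\phi(Z_k)$ in $B_1$, and that \eqref{def} holds for balls in $B_1$. Put
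$$\beta_*=\min\{3\alpha/2,\ \alpha_0+\alpha/2,\ b/2\}.$$
Assume either that $0<\sigma\leq\beta_*$ and $\sigma<\alpha_k$, or that $k=3$ and $\sigma=\alpha_3<\beta_*$. Then $\ex(y,r)\leq Cr^{2\sigma}$ for $y\in B_{c_2}$ and $r\leq c_2$. The constants $C$ and $c_2$ do not depend on the minimizer.
\end{prop}

\begin{proof}
Let $y\in K$, let $I$ be the set of maximal labels at $y$, and suppose that $B(y,4\rho)\subset B_1$ meets no other chamber. Translate and rotate so that $y=0$ and $\nabla(G_i-G_j)(0)=n_{ij}$ for $i,j\in I$. Build $\phi=\id+\xi$ as above, using only the labels in $I$. Then $E=V[\xi]$ in $B_{4\rho}$, where $V$ is now the cone partition with label set $I$, and $\xi(0)=0$, $|D\xi(x)|\leq C|x|^\alpha$.

Let $\psi$ be supported in $B_r$, $r\leq\rho$, with $\Lip\psi\leq Mr^\alpha\leq\frac1{10}$. Apply \eqref{def} to $\Theta=(\id+\xi+\psi)\circ(\id+\xi)^{-1}$. By \eqref{cal} and \eqref{lin},
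\begin{equation}\label{almost}
\D(\xi;B_r)\leq\D(\xi+\psi;B_r)+C_Mr^{d+2\beta_*}.
\end{equation}

Call the situation \emph{critical} if $k=3$, $|I|=4$ and $\sigma=\alpha_3$. Let $\mathcal P$ be the space of rigid fields, enlarged in the critical case by the fields of Lemma \ref{spec}(ii). Let $1+\gamma_*$ be the least degree of a Jacobi field not in $\mathcal P$. Then $\gamma_*>\sigma$. In the critical case choose $\beta\leq\beta_*$ with $\alpha_3<\beta<\gamma_*$. Otherwise take $\beta=\sigma$. Fix $\gamma\in(\beta,\gamma_*)$, and put
$$a(r)^2=\min_{P\in\mathcal P}r^{-d}\D(\xi-P;B_r).$$
We claim that
\begin{equation}\label{half}
a(r/2)\leq2^{-\gamma}a(r)+Cr^\beta\qquad(r\leq\rho).
\end{equation}

If not, there is a sequence of counterexamples, with the same $I$, such that $a(r)/r^\beta\to\infty$. Since $a(r)\leq Cr^\alpha$, we have $r\to0$. Let $P$ be optimal, with its constant part chosen by \eqref{poinc}. As $\mathcal P$ is finite dimensional and spanned by homogeneous fields, we can represent $P$ so that $r^{-1}|\xi-P|+|D(\xi-P)|\leq Cr^\alpha$ in $B_r$. The fields
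$$\xi^n(x)=\frac{(\xi-P)(rx)}{r\,a(r)}$$
satisfy $\D(\xi^n;B_1)=1$, and a subsequence converges weakly to some $\xi^\infty\in\mathcal X(B_1)$.

Let $\tilde\psi$ be either a fixed Lipschitz field with compact support in $B_1$, or $\zeta\xi^n$ for a fixed cutoff $\zeta$. For $|s|\leq1$ we may use $\psi=s\,r\,a(r)\tilde\psi(\cdot/r)$ in \eqref{almost}. Since $P$ is a Jacobi field, we get
$$0\leq2s\D(\xi^n,\tilde\psi)+Cs^2+o(1).$$
Thus $\D(\xi^n,\tilde\psi)\to0$. The first choice of $\tilde\psi$ shows that $\xi^\infty$ is a Jacobi field. The second gives $\D(\xi^n,\zeta\xi^n)\to0=\D(\xi^\infty,\zeta\xi^\infty)$, so the convergence is strong in $\mathcal X(B_{1/2})$. Lemma \ref{spec}(i) now gives $\limsup a(r/2)/a(r)\leq2^{-\gamma_*}$. This contradiction proves \eqref{half}.

Iterating \eqref{half} gives $a(r)\leq C(r/\rho)^\beta(a(\rho)+\rho^\beta)$. In the noncritical case, we compare $a$ with $\ex$ using $\nu_{ij}=n_{ij}-\nabla\xi_{ij}+O(r^{2\alpha})$. The relevant rotations can be taken of the form $\id+A+O(r^{2\alpha})$, with $|A|\leq Cr^\alpha$. Hence
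$$\ex(y,r/2)\leq C(a(r)^2+r^{4\alpha}),\qquad a(r)^2\leq C(\ex(y,2r)+r^{4\alpha}).$$
Since $\sigma\leq2\alpha$, it follows that
\begin{equation}\label{stratum}
\ex(y,r)\leq C(r/\rho)^{2\sigma}\big(\ex(y,2\rho)+\rho^{2\sigma}\big)\qquad(r\leq2\rho).
\end{equation}

In the critical case all labels are present at $y$, so we can take $\rho=\frac18$ when $y\in B_{1/2}$. Between the scales $r$ and $r/2$, the component of degree $1+\alpha_3$ of the optimal $P$ changes by at most $Cr^{\beta-\alpha_3}$. These changes are summable, so this component stays bounded. Comparing with the rigid part of $P$ gives $\ex(y,r)\leq Cr^{2\alpha_3}$.

We finish by downward induction on $|I|$, reducing $c_2$ at each step. If all labels are present at $y$, the estimate is proved. Otherwise let $4\rho$ be the distance from $y$ to the nearest other chamber, so that $\rho\leq C(|y|+\eta)$. There is a point $y'$ within $C\rho$ of $y$ that has strictly more labels. For the cone this is seen by moving in the direction $p_l$, where $l$ is the new label, and $\phi$ is bi-Lipschitz. For $r\geq\rho$ we have $\ex(y,r)\leq C\ex(y',Cr)\leq Cr^{2\sigma}$, and for $r\leq\rho$ we use \eqref{stratum}. Finally, a ball not centered on $K$ either misses $K$ or lies in a ball of twice the radius centered on $K$.
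\end{proof}

\subsection{Conclusion about regularity}

\begin{proof}[Proof of Theorem \ref{main}]
Normalize so that $x=0$, $r=1$ and $Z=Z_k$. Suppose first that $\alpha<\frac12$. Lemma \ref{start} gives, after rescaling, the hypotheses of Proposition \ref{decay} with $\varepsilon_0$ as small as we wish. Proposition \ref{param} then gives $\phi$ and the tangent cones. For minimizers of $J$ we use $b=1$ here.

Now let $\alpha\geq\frac12$, so that $\alpha_k>\frac12$ and $b\geq1$. Choose $\alpha_0<\frac12$ with $2\alpha_0>\alpha$. The first part gives a $C^{1,\alpha_0}$ parametrization, and Proposition \ref{decay} gives $\omega_2(y,r)\leq r^{2\alpha_0}$. So \eqref{def} holds, and Proposition \ref{better} applies. Its conclusion gives the hypotheses of Proposition \ref{param} with exponent $\sigma$, after we zoom in by a fixed factor, provided that $\varepsilon_0$ is small compared with this factor.

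We repeat this argument. The iterates of $s\mapsto\min\{3s/2,\alpha_0+s/2\}$ increase to $2\alpha_0>\alpha$. So finitely many steps reach any $\alpha\leq b/2$ with $\alpha<\alpha_k$. If $k=3$ and $\alpha=\alpha_3<b/2$, we first reach an exponent so close to $\alpha_3$ that $\beta_*>\alpha_3$, and make one more step. The zoom factors are fixed first, then $\varepsilon_0$, and finally $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
Call a point of $K$ singular if no blow-up at this point is a simplex cone. By Theorem \ref{main}, singular points of a convergent sequence of minimizers, with gauges $o(1)t^b$, can accumulate only at singular points of the limit. At a point where $\omega_2\to0$, the blow-ups are minimizers $(0,K_\infty)$ with gauge $0$. Such sets are Almgren minimal, their own blow-ups are cones, and a minimal product $Z_0\times\R^j$ has a minimal factor $Z_0$; see \cite{d2}. Federer's dimension reduction therefore applies, as in \cite{afh}. If the set in the statement has positive $H^s$ measure, it produces a minimal cone $Z_0\times\R^j$ with $j\geq s$ which is not a simplex cone. By Taylor's classification \cite{ta}, $N-j\geq4$.
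\end{proof}

\section{Optimality}

Our examples are partitions $E$ which minimize perimeter up to an error $\Lambda r^{d+b}$ in balls of radius $r$. We recall the standard consequences of the density estimates for such partitions \cite[Chapter 30]{ma}. The support $K$ of $\Ha\res\partial E$ satisfies $\Ha(K\setminus\partial E)=0$. Also, if $\Lambda$ is bounded, $L^1$ convergence of the partitions implies local Hausdorff convergence of the sets $K$.

The pair $(0,K)$ is then a reduced minimizer with gauge $\Lambda r^b$. Indeed, let $L$ be a competitor in $B$. Give each component of $\Omega\setminus L$ the label of its points outside $B$, or an arbitrary label if it has none. This defines a competing partition whose boundary lies in $L$.

\subsection{The exponent}

\begin{proof}[Proof of Theorem \ref{sharp}]
(a) Take $z$ in the relative interior of $F_{01}$, as close to $0$ as we wish. Let $\zeta$ be a cutoff equal to $1$ near $z$, whose support meets no other face. Let $E=V[t\zeta|x-z|^{1+b/2}n_{01}]$. Then $\ex(y,r)\leq Ct^2r^b$ for all $y$ and $r$. By \eqref{cal}, applied with the optimal rotation, $E$ is almost minimal with gauge $Ct^2r^b$. For small $t$ the hypotheses of Theorem \ref{main} hold, but $K$ is not $C^{1,\alpha}$ at $z$.

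(b) Products of minimal partitions with $\R^{N-3}$ are minimal, so it is enough to find an example in $\R^3$ whose normals are not $C^\alpha$ on the faces. Let $1+\gamma_*$ be the first degree above $1+\alpha_3$ in Lemma \ref{spec}. Fix $\alpha'$ with $\alpha_3<\alpha'<\min(\alpha,\gamma_*)$.

\emph{Step 1: slow decay persists.} There are $\theta,\delta>0$ with the following property. Let $E$ be minimal in $B(y,r)$, let $y$ be a point of type $3$, and suppose $0<\ex(y,r)\leq\delta$. Then
\begin{equation}\label{three}
\ex(y,\theta r)\geq\theta^{2\alpha'}\ex(y,r)\quad\Longrightarrow\quad\ex(y,\theta^2r)\geq\theta^{2\alpha'}\ex(y,\theta r).
\end{equation}
Fix $\theta$ small and suppose that this fails as $\delta\to0$. Normalize so that $B(y,r)=B_{40}$, the optimal rotation is the identity, and $X_n=e_{E^n}(B_{40})$. By Proposition \ref{decay} and Lemma \ref{flat}, all four chambers of the flat limit touch $0$, so this limit is $V$. Proposition \ref{blow} and Lemma \ref{lip}(iii) give, for $s<1$,
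$$\frac{\ex_n(0,s)}{X_n}\to\bar e(s):=\min_As^{-2}\D(\xi-Ax;B_s).$$
We used here that optimal rotations are within $C\sqrt{X_n}$ of the identity, because the $n_{ij}$ span $\R^3$. We have $\bar e(40\theta)\geq\theta^{2\alpha'}/1600$. The terms of degree greater than $1+\alpha_3$ contribute at most $(40\theta)^{2\gamma_*}$ to $\bar e(40\theta)$, which is less than half of it if $\theta$ is small. Therefore
$$\bar e(40\theta^2)\geq\tfrac12\theta^{2\alpha_3}\bar e(40\theta)>\theta^{2\alpha'}\bar e(40\theta)$$
for small $\theta$. This is a contradiction.

\emph{Step 2: the example.} Let $P$ be a Jacobi field of degree $1+\alpha_3$ with $\D(P;B_{40})=\frac12$, cut off outside $B_{50}$. Let $E^t$ minimize perimeter among the partitions equal to $V[tP]$ outside $B_1$. By \eqref{cal} and \eqref{lin},
$$e_{E^t}(B_s)\leq t^2(\D(P;B_s)+o(1))\qquad\text{for }1<s\leq40.$$
Thus $E^t\to V$, and Lemma \ref{lip} applies with $X=t^2$. Its limit $\xi$ satisfies $\D(\xi;B_2)\leq\D(P;B_2)$. By \eqref{tilt}, $\xi-P$ is constant on each face outside $B_1$, so it is a translation there. As $P$ is a Jacobi field,
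$$\D(\xi;B_2)=\D(P;B_2)+\D(\xi-P;B_2).$$
So $\xi-P$ is a translation everywhere, and $t^{-2}e_{E^t}\wto\D(P;\cdot)$ in $B_2$.

By Theorem \ref{main}, $E^t$ has a point $y_t\to0$ of type $3$. Lemma \ref{lip}(iii) gives $t^{-2}\ex(y_t,r)\to r^{2\alpha_3}\D(P;B_1)$ for $r<1$. So for small $t$ the hypothesis of \eqref{three} holds with $r=\frac12$. By Proposition \ref{decay}, $\ex(y_t,r)\leq\delta$ for all $r\leq\frac12$. Iterating \eqref{three}, we get $\ex(y_t,\theta^l/2)\geq\theta^{2\alpha'l}\ex(y_t,\frac12)>0$ for all $l$. If the normals were $C^\alpha$ on the faces, comparison with the tangent cone at $y_t$ would give $\ex(y_t,r)\leq Cr^{2\alpha}$. This is impossible, since $\alpha>\alpha'$.
\end{proof}

\subsection{The other minimal cones}

Let $Z$ be a minimal cone, with partition $E^0$. Put $\Sigma=Z\cap\partial B_1$, $n=N-2$ and $\Pi=\{v:Z+v=Z\}$. We shall perturb $\Sigma$ so that it looks smaller from every point near $0$. This is modeled on the entropy stability of Colding and Minicozzi \cite{cm}. The summation over chambers used below is in the spirit of Milman and Neeman \cite{mn}.

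By Theorem \ref{main} and Corollary \ref{dim}, $Z$ is of type $1$ or $2$ outside a closed cone $S$. This cone is the union of countably many $C^1$ manifolds of dimension $N-3$ and a set of dimension at most $N-4$. Outside $S$, the faces are smooth up to the triple junctions (\cite{kns}; see \cite[Corollary 5.6]{mn}).

Call a Lipschitz tangent field $Y$ on the sphere \emph{admissible} if it vanishes near $S$ and is smooth on each closed face of $\Sigma$. Let $Q$ be the second variation of the area of $\Sigma$, and let $Y^\perp$ be the part of $Y$ normal to $Z$. Put
$$Q_0(Y)=Q(Y)+n\|Y^\perp\|^2,\qquad\mathcal T=\{v^\perp:v\in\R^N\}\subset L^2(\Sigma).$$
If $f$ denotes the normal component of $Y$, the second variation formula for triple junctions \cite{hmrr,mn} reads
\begin{equation}\label{second}
Q_0(Y)=\int_\Sigma\big(|\nabla f|^2-|\mathrm{II}|^2f^2\big)-\int_{\text{junctions}}\big(q_1f_1^2+q_2f_2^2+q_3f_3^2\big).
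\end{equation}
Here $f_1,f_2,f_3$ are the values on the three faces. The curvature coefficients $q_i$ do not depend on $Y$, and satisfy $q_1+q_2+q_3=0$.

\begin{lem}\label{index}
If $Q_0(Y)\geq n\dist(Y^\perp,\mathcal T)^2$ for all admissible $Y$, then $Z$ is a simplex cone.
\end{lem}

\begin{proof}
The compact set $S\cap\Sigma$ has $\sigma$-finite $H^{n-2}$ measure, and $\Sigma$ has bounded area ratios. So this set has zero capacity: there are smooth cutoffs $0\leq\zeta\leq1$, vanishing near it, with $\zeta\to1$ almost everywhere and $\int_\Sigma|\nabla\zeta|^2\to0$.

Let $W_i$ be the components of $\R^N\setminus Z$. Each face separates two different components. Let $Y_i$ be an admissible field whose normal component is $\zeta$ on $\partial W_i$, toward $W_i$, and $0$ on the other faces. These values are compatible at the junctions. Only finitely many $W_i$ touch the support of $\zeta$. When we sum \eqref{second} over $i$, each face is counted twice and the junction terms cancel. Hence
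$$n\sum_i\dist(Y_i^\perp,\mathcal T)^2+2\int_\Sigma|\mathrm{II}|^2\zeta^2\leq2\int_\Sigma|\nabla\zeta|^2\to0 .$$
So the faces are flat. Moreover, for each $i$ there is a vector $v_i$ whose normal component is $1$ on $\partial W_i$ and $0$ on the other faces.

If a finite combination $\sum a_iv_i$ lies in $\Pi$, then $a_i=a_j$ across every face. So $\sum a_i1_{W_i}$ has zero derivative, and all the $a_i$ are equal. Therefore the number $M$ of components is finite, and $M\leq\dim\Pi^\perp+1$.

Near each point of $Z\setminus S$, the set $Z$ coincides with a simplex cone. So the measure $\nu\otimes\nu\,\Ha\res Z$ is locally a Hessian off $S$. Its curl also vanishes across $S$, by a cutoff argument, because $H^{N-2}(S)=0$ and the mass of a ball is at most $Cr^{N-1}$. Hence this measure is the Hessian of a convex function $U$. The gradient of $U$ is a constant $\pi_i$ on $W_i$, and $\pi_i-\pi_j$ is the unit normal on any common face. Thus the $\pi_i-\pi_j$ span $\Pi^\perp$. Since $M\leq\dim\Pi^\perp+1$, the $\pi_i$ are affinely independent.

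Finally $U-U(0)=\max_i\pi_i\cdot x$, because the $W_i$ are cones. So the $W_i$ are the normal cones at the vertices of a simplex. Any two of them share a face, so all the edges of this simplex have length $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
By Lemma \ref{index}, there is an admissible $Y$ with $Q_0(Y)<n\dist(Y^\perp,\mathcal T)^2$.

\emph{Step 1: the perturbed link.} For $\omega\in\partial B_1$ put
$$\Phi_t(\omega)=\frac{\omega+tY(\omega)}{|\omega+tY(\omega)|},\qquad\varpi_x(\omega)=\frac{\omega-x}{|\omega-x|},\qquad\mathcal A(t,x)=H^n(\varpi_x\Phi_t\Sigma).$$
The function $\mathcal A$ is smooth near $(0,0)$. For small $x\in\Pi$ we have $\varpi_x\Sigma=\Sigma$. Since $\Sigma$ is stationary, $(0,x)$ is then a critical point of $\mathcal A$, with value $\mathcal A(0,0)$.

Let $Y_v=v-(v\cdot\omega)\omega$. The first variation of any $n$-dimensional rectifiable subset of the sphere along $Y_v$ is $-n\int v\cdot\omega$. Differentiating this along a field $Y'$, and using the stationarity of $\Sigma$, gives $Q(Y',Y_v)=-n\int_\Sigma Y'^\perp\cdot v^\perp$. So the Hessian of $\mathcal A$ at $(0,0)$ is
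$$(t,v)\mapsto Q(tY-Y_v)=t^2Q_0(Y)-n\|tY^\perp-v^\perp\|^2 .$$
It is negative definite on $\R\times\Pi^\perp$. By continuity, the same is true at the points $(0,x)$ with $x\in\Pi$ small. Taylor's formula gives $\eta,c_3>0$ such that
\begin{equation}\label{drop}
\mathcal A(t,x)\leq\mathcal A(0,0)-c_3t^2\qquad\text{for }|t|,|x|\leq\eta .
\end{equation}

\emph{Step 2: the minimizers.} Let $\Psi_t(r\omega)=r\Phi_{t\zeta(r)}(\omega)$, where $\zeta$ is a cutoff supported in $(\frac12,2)$ and equal to $1$ near $1$. For small $t>0$, let $E^t$ minimize
$$\Ha(\partial E\cap B_3)+t\Big(\sum_i|(E_i\triangle E_i^0)\cap B_1|\Big)^2$$
among the partitions equal to $\Psi_tE^0$ outside $B_1$. The area of each of these partitions is at least that of $E^0$, while the area of $\Psi_tE^0$ exceeds it by at most $Ct^2$. Hence $\sum_i|(E^t_i\triangle E^0_i)\cap B_1|\leq Ct^{1/2}$. The corresponding sets $K_t$ thus converge to $Z$ locally in $B_1$, and $(0,K_t)$ is a minimizer in $B_1$ with gauge $Ctr$.

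\emph{Step 3: all densities drop.} We follow the extended monotonicity argument of \cite{eww}. Fix $|x|\leq\eta$. Let $\tilde E$ be equal to $E^t$ in $B_1$, and outside $B_1$ to the cone with vertex $x$ over the boundary data. Write $z=y-x$ and $M(r)=\Ha(\partial\tilde E\cap B(x,r))$.

For $\varphi\geq0$ with compact support, the forward flow of $-\varphi(|z|)z$ leaves $\tilde E$ unchanged outside $B_1$. So it produces competitors for $E^t$. Taking the derivative of the penalty term into account, we get
$$\int_{\partial\tilde E}\dv_{\partial\tilde E}(\varphi z)\leq Ct^{3/2}\int_{\partial\tilde E\cap B_2}\varphi\,|z\cdot\nu| .$$
Choose $\varphi=(\max(|z|,\rho)^{-d}-R^{-d})_+$, with $\rho$ small and $R$ large. The left side is
$$d\Big(\frac{M(\rho)}{\rho^d}-\frac{M(R)}{R^d}+\int_{\partial\tilde E\cap\{\rho<|z|<R\}}\frac{(z\cdot\nu)^2}{|z|^{d+2}}\Big).$$
By Young's inequality and $M(r)\leq Cr^d$, the right side is at most the last of these terms plus $Ct^3+C\rho$. As $R\to\infty$, $M(R)/R^d$ tends to $\mathcal A(t,x)/d$. With \eqref{drop}, we obtain for small $t$
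\begin{equation}\label{less}
\limsup_{\rho\to0}\frac{\Ha(K_t\cap B(x,\rho))}{\rho^d}\leq\frac{\mathcal A(0,0)-c_3t^2}d+Ct^3<\Ha(Z\cap B_1),
\end{equation}
for all $|x|\leq\eta$.

\emph{Step 4: conclusion.} For an invertible matrix $L$, put
$$\vartheta(L)=\Ha(LZ\cap B_1)=\frac{|\det L|}d\int_\Sigma\frac{|L^{-T}\nu|}{|L\omega|^d}.$$
This function is real analytic, and $L$ is a critical point whenever the cone $LZ$ is stationary. By the \L ojasiewicz inequality, after reducing $\eta$, every critical point with $|L-\id|\leq\eta$ satisfies $\vartheta(L)=\vartheta(\id)$.

Suppose that $K_t=\phi(Z)$ near $\phi(0)$, with $|\phi(0)|+|D\phi(0)-\id|\leq\eta$. The tangent cone of $K_t$ at $\phi(0)$ is $D\phi(0)Z$, and it is stationary because $K_t$ is almost minimal. The density of $K_t$ at this point is then $\vartheta(\id)=\Ha(Z\cap B_1)$, which contradicts \eqref{less}. Taking $t$ small and rescaling $B_{1/2}$ to $B_1$ proves the theorem.
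\end{proof}

\end{document}
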